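\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}

\begin{document}

\title[Unbounded denominators, Jacobi forms, and false theta functions]{Unbounded denominators for Jacobi forms and the origin of false theta functions in vertex algebras}
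\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an unbounded denominators theorem with elliptic variables. Suppose that a $q$-series has integer Laurent polynomials as coefficients and satisfies a monic modular differential equation, in $\tau$ alone, with quasi-Jacobi coefficients. We show that it is then given by a formula of Weyl type: it is a sum of quasi-Jacobi forms of congruence level, multiplied by rational functions with cyclotomic denominators. This applies to the characters of every quasi-lisse vertex operator algebra, refined by any torus of automorphisms. As a consequence, the characters of its orbifolds by compact connected groups are sums of quasimodular forms times false or indefinite theta series.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

The aim of this paper is to explain why false theta functions appear in characters of vertex algebras. We show that the shape of these characters is forced by two properties: a modular differential equation, and the integrality of their coefficients.

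We begin with the example of rank one. Throughout, $e(x):=e^{2\pi ix}$, $\tau=u+iv\in\HH$, $q:=e(\tau)$, and $\zeta:=e(z)$. The triplet algebra $W(p)$, $p\ge2$, is $C_2$-cofinite \cite{AdM}. It carries an action of $\C^\times$, and its refined character is
\begin{equation}\label{triplet}
\frac{\zeta^{1/p}\theta(z,\tau)-\zeta^{-1/p}\theta(-z,\tau)}{(\zeta-\zeta^{-1})\eta(\tau)},\qquad \theta(z,\tau):=\sum_{n\in\frac{p-1}{2p}+\Z}\zeta^{2n}q^{pn^2}.
\end{equation}
The constant term in $\zeta$ is the character of the singlet algebra $W(p)^{\C^\times}$. Because of the denominator $\zeta-\zeta^{-1}$, it equals $\eta^{-1}$ times the false theta function $\sum\operatorname{sgn}(n)q^{pn^2}$.

The algebras attached to other root lattices have similar characters, with the Weyl denominator in place of $\zeta-\zeta^{-1}$ \cite{BM,FT,Su}. For $\mathfrak{sl}_3$, Bringmann, Kaszian, and Milas \cite{BKM} proved that the resulting false theta function is a sum of quantum modular forms of depth two. They suggested that the good behaviour of such functions is due to their origin in vertex algebras. The transformation laws of false theta functions have since been found in every rank \cite{BKMN,Mu}. To apply them to a vertex algebra, however, one must already know a formula like \eqref{triplet}.

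The general modularity theorems do not provide one. Those of Zhu \cite{Zhu}, Miyamoto \cite{Mi}, and Arakawa and Kawasetsu \cite{AK} concern unrefined characters. Refined characters were shown to be Jacobi forms by Krauel and Mason \cite{KM} for strongly regular algebras. Recently Arakawa, van Ekeren, and Li \cite{AEL} proved Jacobi invariance for quasi-lisse algebras under a semisimplicity condition. Both results require the torus to be generated by fields of weight one, which control the dependence on $z$. The algebra $W(p)$ has no such fields, and \eqref{triplet} is not a Jacobi form. For a general torus, Zhu's method yields only an ordinary differential equation in $\tau$, in which $z$ is a parameter.

Our main result says that this one equation suffices. Let $z\in\C^r$, $\zeta_j:=e(z_j)$, and $\zeta^\lambda:=e(\lambda\cdot z)$. Modular differential equations and quasi-Jacobi forms are defined in Subsection \ref{sec:qj}.

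\begin{theorem}\label{main}
Let $F=q^h\sum_{n\ge0}F_nq^n$ with $h\in\C$ and $F_n\in\Z[\zeta_1^{\pm1},\dots,\zeta_r^{\pm1}]$. If $F$ satisfies a monic modular differential equation, then
\begin{equation}\label{weyl}
F(z,\tau)=\frac{\sum_j\zeta^{\mu_j}\phi_j(z,\tau)}{\prod_i\left(1-\zeta^{\lambda_i}\right)}.
\end{equation}
Here the sum and the product are finite, $\lambda_i\in\Z^r\setminus\{0\}$, $\mu_j\in\Q^r$, and the $\phi_j$ are quasi-Jacobi forms of congruence level, possibly of different indices.
\end{theorem}

No transformation law, differential equation, or meromorphic continuation in $z$ is assumed. The theorem extends the unbounded denominators theorem of Calegari, Dimitrov, and Tang \cite{CDT}, which we use to control the level. For $r=0$ it says that integral solutions of monic modular differential equations are sums of congruence quasimodular forms, even in the presence of logarithms; compare the questions at the end of \cite{CDT}.

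\begin{remark}
By \eqref{triplet}, neither the denominator nor the factors $\zeta^{\mu_j}$ can be omitted. Integrality is needed at every prime $p$. Indeed, the $p$-th root of the product $\Theta$ in \eqref{Theta} satisfies an equation of order one and has coefficients in $\Z[\frac1p]$, but it has branch points.
\end{remark}

A vertex operator algebra $V=\bigoplus_{n\ge0}V_n$ is \emph{quasi-lisse} if it is finitely strongly generated and $\operatorname{Spec}V/C_2(V)$ has finitely many symplectic leaves \cite{AK}. This includes all $C_2$-cofinite algebras. By a \emph{module} we mean one of the form $M=\bigoplus_{n\ge0}M_{h_0+n}$, with finite-dimensional $L(0)$-eigenspaces.

\begin{theorem}\label{voa}
Let $V$ be quasi-lisse of central charge $c$. Suppose that $(\C^\times)^r$ acts on $V$ by automorphisms, and compatibly on a module $M$. Then $\operatorname{tr}_M\zeta\,q^{L(0)-c/24}$ has the form \eqref{weyl}.
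\end{theorem}

By a \emph{polyhedral theta series} we mean a series $\sum_{n\in\Z^m\cap\Pi}\chi(n)P(n)q^{\mathcal Q(n)}$ that converges absolutely on $\HH$. Here $\Pi$ is a rational polyhedron, $\chi$ is periodic, $P$ is a polynomial, and $\mathcal Q$ is a rational quadratic polynomial. Positive definite $\mathcal Q$ give the false theta functions, and indefinite $\mathcal Q$ give series of Hecke type.

\begin{corollary}\label{orb}
Let a compact connected Lie group $G$ act on a quasi-lisse $V$, and compatibly on a module $M$. For every irreducible representation $W$ of $G$, the character of the $V^G$-module $\operatorname{Hom}_G(W,M)$ is a finite sum of polyhedral theta series, multiplied by weakly holomorphic congruence quasimodular forms of weights in $\frac12\Z$. In particular, this holds for the character of $V^G$.
\end{corollary}

If the $\phi_j$ are Jacobi forms without poles, as in \eqref{triplet} and \cite{BKM}, then only false theta functions of rank at most $\operatorname{rank}G$ occur.

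The main new tool is a holonomy bound, Proposition \ref{bound}. It plays the integrality of $F$ at the cusp $\infty$ against its quasi-periodic expansion at the cusp $0$. The critical exponent in this argument is $2r+3$, which is exactly the transcendence degree of the field of quasi-Jacobi functions. The proof follows the slope method of Bost \cite{Bo}, with heights over $\Q(\zeta)$ as in Moriwaki \cite{Mo}. The use of mean growth instead of maximal growth comes from \cite{CDT}.

Section 2 collects preliminaries. In Section 3 we prove the holonomy bound and deduce that $F$ satisfies linear differential equations in $z$. In Section 4 we construct the indices and split $F$ accordingly. Section 5 completes the proof of Theorem \ref{main}, and Section 6 treats vertex algebras. Section 7 lists some open problems.

\section{Preliminaries}

\subsection{Quasi-Jacobi forms}\label{sec:qj}
Let $D:=q\frac{\partial}{\partial q}$ and $G_k:=-\frac{B_k}{2k}+\sum_{n\ge1}\sigma_{k-1}(n)q^n$. For a single variable $z$, set
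\begin{equation}\label{Theta}
\Theta(z):=q^{\frac1{12}}\prod_{n\ge1}(1-\zeta q^n)(1-\zeta^{-1}q^n),\qquad\vartheta(z):=\bigl(\zeta^{\frac12}-\zeta^{-\frac12}\bigr)\Theta(z).
\end{equation}
Then $\vartheta$ is a Jacobi form of weight $0$ and index $\frac12$ with a congruence multiplier. With a prime denoting $\zeta\frac{\partial}{\partial\zeta}$, put $A:=\vartheta'/\vartheta$ and $\wp:=-A'-2G_2$. We have
\[
A(z+\tau)=A(z)-1,\qquad A\left(\tfrac z\tau,-\tfrac1\tau\right)=\tau A(z,\tau)+z,\qquad D\Theta=\tfrac12\left(A^2-\wp\right)\Theta .
\]

Fix a finite set $\Lambda\subset\Z^r\setminus\{0\}$ that contains the standard basis. We enlarge it when convenient. Let $R_0$ be the $\C$-algebra generated by $G_4$, $G_6$, and the functions $A(\lambda\cdot z)$, $\wp(\lambda\cdot z)$, $\wp'(\lambda\cdot z)$ for $\lambda\in\Lambda$. The latter have weights $1,2,3$. Put $R:=R_0[G_2]$. Both rings are graded by weight, and $R$ is stable under differentiation in $\tau$ and $z$. The Serre derivative $\fd$, which is $D+2kG_2$ in weight $k$, preserves $R_0$ (see \cite{Lib}). The fraction field $K$ of $R$ has transcendence degree $2r+3$. A transcendence basis consists of $G_2,G_4,G_6$ and the $A(z_j),\wp(z_j)$.

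\begin{definition}
A \emph{monic modular differential equation} is an equation $\cL F=0$ with
\[
\cL=\fd^\nu+g_1\fd^{\nu-1}+\dots+g_\nu ,
\]
where $F$ is given weight $0$ and $g_j\in R_0$ has weight $2j$, for some choice of $\Lambda$.
\end{definition}

\begin{definition}
Let $Q$ be a rational quadratic form on $\C^r$. A \emph{quasi-Jacobi form of index $Q$} is a polynomial in $G_2,A(z_1),\dots,A(z_r)$ whose coefficients are meromorphic Jacobi forms of index $Q$ and integral weight for a group $\Gamma\ltimes(N\Z^r)^2$, with $\Gamma\subset\SL_2(\Z)$ of finite index. We require these coefficients to be meromorphic at the cusps, with poles only along $\lambda\cdot z\in\Z+\Z\tau$ for finitely many $\lambda\in\Z^r\setminus\{0\}$. The form has \emph{congruence level} if $\Gamma$ can be taken to be a congruence subgroup.
\end{definition}

\subsection{Restriction to $z=\alpha+\beta\tau$}
For $f\in R$ and $\alpha,\beta\in\C^r$, define $f^{\alpha,\beta}(\tau)$ by replacing each $A(\lambda\cdot z)$ by $A(\lambda\cdot z)+\lambda\cdot\beta$ and then setting $z=\alpha+\beta\tau$. For $\beta\in\Z^r$ this is just $f(\alpha,\tau)$. It follows that $f\mapsto f^{\alpha,\beta}$ is well defined and commutes with $D$, since at fixed $z$ both assertions are polynomial in $\beta$. For $f\in R_0$ of weight $k$ we have
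\begin{equation}\label{cov}
f^{\alpha,\beta}(\tau+1)=f^{\alpha+\beta,\beta}(\tau),\qquad f^{\alpha,\beta}\left(-\tfrac1\tau\right)=\tau^kf^{-\beta,\alpha}(\tau).
\end{equation}
We may thus regard $K':=K(\tau)$ as a field of functions of $(\alpha,\beta,\tau)$. The group $\SL_2(\Z)$ acts on it, by M\"obius transformations in $\tau$ and linearly in $(\alpha,\beta)$. An element $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ multiplies $f$ as above by $(c\tau+d)^k$, sends $G_2$ to $(c\tau+d)^2G_2-\frac{c(c\tau+d)}{4\pi i}$, and rescales $D$ by $(c\tau+d)^2$. By Zariski density, the same formulas define an action of $\SL_2(\C)$ on $K'$.

We call $\beta\in\C^r$ \emph{irrational} if $\lambda\cdot\beta\notin\Q$ for all $\lambda\in\Z^r\setminus\{0\}$.

\begin{lemma}\label{dense}
If $0\ne f\in R[\tau]$ and $\alpha$ or $\beta$ is irrational, then $f^{\alpha,\beta}\not\equiv0$. The field of $D$-constants of $K'$ is $\C$.
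\end{lemma}

\begin{proof}
By \eqref{cov} we may assume that $\beta$ is irrational. Let $\tau\to\infty$ along a ray on which $\im(\lambda\cdot\beta\tau)/v\notin\Z$ for all $\lambda\in\Lambda$. The shift of the $A(\lambda\cdot z)$ is an automorphism of $R[\tau]$. So near this ray the shifted $f$ is a nonzero convergent series in the monomials $\tau^j\zeta^\lambda q^n$. These restrict to nonzero multiples of the distinct functions $\tau^jq^{n+\lambda\cdot\beta}$, which gives the first claim. If $D(f/g)=0$, then $(f-cg)^{\alpha,\beta}\equiv0$ for some $c\in\C$, and hence $f=cg$.
\end{proof}

\subsection{Cusp expansions}\label{sec:cusp}
Let $\beta$ be close to a real irrational point $\beta_0$. The coefficients of $\cL^{0,\beta}$ are convergent power series in $q$ and in the $q^{\{\lambda\cdot\beta\}}$, $q^{1-\{\lambda\cdot\beta\}}$, and are polynomial in $\beta$. Write these variables as $q^{\rho_1(\beta)},\dots,q^{\rho_s(\beta)}$. The $\rho_i$ are affine functions with integer coefficients, positive at $\beta_0$.

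As $\cL$ is monic, the method of Frobenius applies. Since the $\rho_i$ are positive, there are no small divisors and only finitely many possible resonances. After moving $\beta_0$, we may assume that the roots $\Delta(\beta)$ of the indicial equation are holomorphic near $\beta_0$, and that each resonance holds there identically or nowhere. Then $\cL^{0,\beta}$ has a fundamental system of solutions, each a finite sum of terms
\begin{equation}\label{cusp}
\tau^jq^{\Delta(\beta)}\Phi\left(\beta;q^{\rho_1(\beta)},\dots,q^{\rho_s(\beta)}\right)
\end{equation}
with $\Phi$ holomorphic near $(\beta_0;0)$. This holds for $\beta$ in a complex neighbourhood of $\beta_0$ and large $\tau$ with $|u|\le8v$. We call such a sum a \emph{cusp expansion}. Its \emph{exponents} are the functions $\Delta+\sum m_i\rho_i$ that occur with a nonzero coefficient.

\subsection{Differential modules}\label{sec:pv}
We use the following consequences of Picard--Vessiot theory \cite{PS}. For a finite-dimensional differential module $\cM$ over $(K',D)$, let $\langle\cM\rangle$ be the category of subquotients of finite direct sums of copies of $\cM$. It is equivalent to the category of finite-dimensional modules over a finite-dimensional $\C$-algebra, namely the span of the Galois group of $\cM$.

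A simple module over $K$ stays simple over $K'$. This follows from Clifford's theorem, because the Galois group of $K'/K$ is the additive group. Finally, if $k\supset\C$ is a field on which $D=0$, then $K'\otimes_\C k$ has no nontrivial differential ideal. The same holds for algebraic extensions of $K'$. In particular, these fields are linearly disjoint from any field of functions of $z$ alone.

\subsection{Four known theorems}\ 

\emph{Unbounded denominators} \cite{CDT}. A weakly holomorphic modular form of integral weight on a finite index subgroup of $\SL_2(\Z)$ with expansion in $\Z((q^{1/N}))$ is modular on a congruence subgroup.

\emph{Chudnovsky--Katz} (see \cite{An}). The minimal differential operator of a $G$-function has regular singularities with rational exponents. This applies to holonomic power series over the integers of a number field, all of whose conjugates have positive radius of convergence.

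\emph{P\'olya--Carlson} \cite{Ca}. If a series in $\Z[[y]]$ converges for $|y|<1$ and continues across some arc of the unit circle, then it equals $P(y)/(1-y^a)^b$ with $P\in\Z[y]$.

\emph{Tur\'an--Nazarov} \cite{Na}. Let $p(t)=\sum_kp_k(t)e^{i\omega_kt}$, with polynomials $p_k$, be an exponential polynomial of order $m:=\sum_k(1+\deg p_k)$. For real intervals $I'\subset I$ and an absolute constant $C_0$,
\[
\sup_I|p|\le e^{|I|\max|\im\omega_k|}\left(C_0|I|/|I'|\right)^m\sup_{I'}|p| .
\]
The case of nonconstant $p_k$ follows from that of constant $p_k$ by letting frequencies coalesce.

\section{A holonomy bound}

In Sections 3--5, $F\ne0$ is as in Theorem \ref{main}, and $\cL F=0$ with $\cL$ of order $\nu$. We call $\xi\in\Z^r$ \emph{transversal} if $\lambda\cdot\xi\ne0$ for all $\lambda\in\Lambda$, and we write $\partial_\xi:=\frac1{2\pi i}\xi\cdot\nabla_z$. The letters $c$ and $C$ denote positive constants whose values may change.

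\subsection{Growth near the real line}

\begin{lemma}\label{conv}
The series $F$ converges uniformly for $z$ in any compact set once $v$ is large. The function $F(\alpha,-\frac1\tau)$ has a cusp expansion in the parameter $\alpha$. Moreover, $h\in\Q$.
\end{lemma}

\begin{proof}
Away from the hyperplanes $\lambda\cdot z\in\Z$, the operator $\cL$ has a regular singularity at $q=0$. So formal solutions converge, locally uniformly in $z$. The maximum principle on small transversal circles extends this across the hyperplanes. By \eqref{cov}, the continuation $F(\alpha,-\frac1\tau)$ is annihilated by $\cL^{0,\alpha}$, which gives the cusp expansion.

The last claim follows as in Anderson and Moore \cite{AM}. If $h\notin\Q$, choose $\sigma\in\operatorname{Aut}(\C)$ with $\kappa:=\sigma(h)-h\ne0$. The generators of $R$ have rational expansions, so $q^\kappa F$ is annihilated by the conjugate of $\cL$. Hence, for a fixed generic $\alpha$, the function $e(-\kappa/\tau)$ is a quotient of two cusp expansions. Along a generic ray, one exponent dominates in each. Thus $e(-\kappa/\tau)$ agrees with a rational function up to exponentially small terms, which is impossible.
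\end{proof}

\begin{lemma}\label{growth}
Let $\xi$ be transversal, $j<\nu$, $k\ge0$, and $\alpha\in\R^r$. Then $D^j\partial_\xi^kF(\alpha,\tau)$ continues holomorphically to $\HH$. For $0<v\le1$ we have
\[
\log\left|D^j\partial_\xi^kF(\alpha,\tau)\right|\le\Psi(\alpha,\tau)+Ck\log\frac{k+2}v,\qquad\int_0^1\Psi(\alpha,u+iv)\,du\le C\log^2\frac2v .
\]
Here $\Psi\ge0$ has period $1$ in $u$ and is independent of $k$, and $C$ is independent of $\alpha$ and $k$.
\end{lemma}

\begin{proof}
Let $\varepsilon(\tau)$ be the minimum of $1$ and of all $|m\tau+n-\lambda\cdot\alpha|$ with $m,n\in\Z$, $m\ne0$, and $\lambda\in\Lambda\cup\{0\}$. It is nondecreasing in $v$ and at least $\min(v,1)$. By Minkowski's theorem, $\varepsilon^2\le2v$.

The functions $\wp$, $\wp'$, $G_4$, $G_6$, $A+\im(z)/v$, and $G_2+\frac1{8\pi v}$ are homogeneous functions of a lattice and a point. They are bounded when the lattice has minimum at least $1$ and the point has distance at least $1$ from it. Hence $f\in R$ of weight $m$ satisfies $f(z,\tau)=O(\varepsilon^{-m})$, provided that $z-\alpha=O(\varepsilon)$ and each $\lambda\cdot z$ has distance at least $c\varepsilon$ from $\Z+\Z\tau$.

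Now fix $u$, let $v$ decrease from a large constant $v_*$, and put $z=\alpha+s\xi$. Only boundedly many points $|s|\le1$ have $\lambda\cdot z\in\Z$ for some $\lambda\in\Lambda$. So, for a small constant $c_1$, we can choose radii $r_l\in[c_12^{-l-1},c_12^{-l}]$ such that the above estimate holds on $|s|=r_l$ while $2^{-l-1}<\varepsilon\le2^{-l}$. During this stage the vector $Y:=(4^{-lj}D^jF)_{j<\nu}$ satisfies $\|\partial_vY\|\le C\varepsilon^{-2}\|Y\|$ on the circle.

The vector $Y$ remains holomorphic inside the circle, because its negative Laurent coefficients in $s$ are analytic in $\tau$ and vanish initially. Passing from $l$ to $l+1$ therefore does not increase its maximum. Gronwall's inequality and Cauchy's estimate give the claim with
\[
\Psi:=C\log\frac2v+C\int_v^{v_*}\varepsilon(u+it)^{-2}dt .
\]
For $v\le1$, the function $\varepsilon^{-2}$ is at most $v^{-1}$ plus the sum of $|m\tau+n-\lambda\cdot\alpha|^{-2}$ over all $n$, $\lambda$, and $0<|m|\le v^{-1/2}$. Each pair $(m,\lambda)$ contributes $\frac{\pi}{|m|v}$ to the integral over $u$. Hence $\int_0^1\varepsilon^{-2}du\le\frac Cv\log\frac2v$, which proves the bound for $\Psi$.
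\end{proof}

\subsection{The bound}
Let $\mathcal B_L$ be the box $L\le\im w\le2L$, $|\re w|\le8L$.

\begin{proposition}\label{bound}
Fix $C$, $N$, and a nonempty open set $\Omega\subset\R^r$. If $d$ is large, then there is no family $g_1,\dots,g_U$ with $C^{-1}\le Ud^{-2r-4}\le C$ that is linearly independent over $\Q(\zeta)$ and has the following properties.
\begin{enumerate}
\item[(a)] We have $g_i\in q^{-Cd}\Z[\zeta^{\pm1}][[q^{1/N}]]$, where $C$ is taken to be an integer.
\item[(b)] For real $\alpha$, the series $g_i(\alpha,\tau)$ converge on $\HH$, and for $0<v\le1$
\[
\int_0^N\max_i\log^+|g_i(\alpha,u+iv)|\,du\le Cd\log^2(d/v).
\]
\item[(c)] Let $\alpha\in\Omega$ and $E,L\ge d$. There is a vector space of exponential polynomials, of order at most $CdE^{r+1}$ and with $|\im\omega_k|\le C$, such that each $g_i(\alpha,-\frac1w)$ is within $e^{-3EL}$ of one of its elements on $\mathcal B_L$.
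\end{enumerate}
\end{proposition}

\begin{proof}
We first bound the leading coefficient of a function $g=\sum c_ig_i(\alpha,\cdot)=aq^n+\cdots$, where $\sum|c_i|^2=1$ and $\alpha$ is real. The function $\psi:=\log|g|+2\pi nv$ is subharmonic and periodic, and tends to $\log|a|$ as $v\to\infty$. So $\log|a|$ is at most the mean of $\psi$ on any horizontal line.

Let $H\ge0$ be the Poisson extension of $\psi^+$ from the line $v=\frac1{|n|+1}$. Then $\psi\le H$ above this line. By (b), the mean of $H$ is at most
\[
m(n):=C'd\log^2(d+|n|)
\]
for some $C'\ge1$. In particular,
\begin{equation}\label{loss}
\log|a|\le m(n).
\end{equation}

For $n>0$, define $E=E(n)$ and $L$ by $L=C_1dE^r$ and $n=EL^2$. We claim that, for suitable large constants $C_1$ and $C_2$,
\begin{equation}\label{gain}
\log|a|\le m(n)-cE(n)\qquad\text{if }\alpha\in\Omega\text{ and }E(n)\ge C_2m(n).
\end{equation}
Let $\tau=-\frac1w$. On the part $|\re w|\le L$ of $\mathcal B_L$ we have $\frac1{3L}\le v\le\frac1L$. The Poisson kernel then gives $H=O(m(n)L)$, so there
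\[
\log|g|\le O(m(n)L)-\tfrac{2\pi}3EL\le-2EL .
\]
We now use (c) and apply the Tur\'an--Nazarov inequality on each horizontal segment. This costs a factor $\exp O(L+dE^{r+1})$, and $dE^{r+1}=EL/C_1$. Hence $\log|g|\le-EL$ on all of $\mathcal B_L$.

The line $v=\frac1{4\pi L}$ contains an interval of length at least $c/L$ on which $\frac1{8\pi L^2}\le|\tau|^2\le\frac1{4\pi L^2}$. On this interval $w\in\mathcal B_L$, so $\psi\le-\frac12EL$. On the rest of the line we use $\psi\le H$. Taking the mean proves \eqref{gain}.

Now consider the matrix of $q$-coefficients of $g_1,\dots,g_U$. Let $n_1<\dots<n_U$ be the exponents of its pivot columns over $\Q(\zeta)$, and let $P\in\Z[\zeta^{\pm1}]$ be the corresponding nonzero minor. For almost every real $\alpha$, the specialized matrix has the same pivots. Choose an orthonormal basis of $\C^U$ adapted to the filtration by order of vanishing. The minor becomes triangular, so $|P(\alpha)|$ is a product of $U$ numbers $|a|$ as above, of orders $n_1,\dots,n_U$. The logarithmic Mahler measure of $P$ is nonnegative. Therefore \eqref{loss} and \eqref{gain} give
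\[
0\le\int_{[0,1]^r}\log|P(\alpha)|\,d\alpha\le\sum_{i=1}^U\left(m(n_i)-cE(n_i)\,\mathbf 1_{E(n_i)\ge C_2m(n_i)}\right),
\]
where $E(n):=0$ for $n\le0$.

We have $E(n)=(n/(C_1d)^2)^{1/(2r+1)}$. So a summand is negative once $n_i$ exceeds a fixed power of $d$, and every summand is at most $O(d\log^2d)$. For $i>U/2$, (a) gives $n_i\ge cd^{2r+4}$, and the summand is at most $-cd^{1+1/(2r+1)}$. For large $d$ the sum is thus negative, a contradiction.
\end{proof}

\subsection{Differential equations in $z$}
We call $f\in\Z[\zeta^{\pm1}]((q^{1/N}))$ \emph{tame} if it satisfies the bound of Lemma \ref{growth} with $j=k=0$, and $f(\alpha,-\frac1\tau)$ has a cusp expansion whose exponents are affine functions with rational coefficients. When several series are considered, their cusp expansions are taken at a common point. The $2r+3$ series
\begin{equation}\label{basic}
24G_2,\quad240G_4,\quad504G_6,\quad2(1-\zeta_j)A(z_j),\quad12(1-\zeta_j)^2\wp(z_j)
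\end{equation}
are tame, by \eqref{cov} and the polynomial growth of their coefficients. They are algebraically independent over $\C(\zeta)$.

\begin{proposition}\label{holo}
\textup{(1)} Every tame series is algebraic over $K(\zeta)$.

\textup{(2)} The derivatives of $F$ of all orders in $z$ and $\tau$ span a finite-dimensional space over $K(\zeta)$.
\end{proposition}

\begin{proof}
Consider the monomials of degree at most $d$ in finitely many tame series, and their products with $\partial_\xi^kF$ for $k\le d$ and a fixed transversal $\xi$. They satisfy (a), and (b) follows from Lemma \ref{growth}.

To check (c), multiply out the cusp expansions and truncate at total degree $C_3E$ in the variables $e(\rho_iw)$. On $\mathcal B_L$ the error is $\exp(O(dL)-cC_3EL)$. This is uniform in a complex neighbourhood of $\alpha$, so $k\le d$ derivatives cost only a factor $\exp O(d\log d)$. For large $C_3$ the error is therefore at most $e^{-3EL}$. The remaining exponents lie in finitely many translates of a fixed lattice of affine functions, and their coordinates in this lattice are $O(E)$. Since the lattice has rank $r+1$, there are $O(E^{r+1})$ of them, and their imaginary parts at real $\alpha$ are bounded. Each is multiplied by a polynomial in $w$ of degree $O(d)$. This proves (c).

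If (1) fails for $f$, then the monomials in $f$ and \eqref{basic} contradict Proposition \ref{bound}. If the $\partial_\xi^kF$ were linearly independent over $K(\zeta)$, then so would their products with the monomials in \eqref{basic}. Hence $F$ satisfies a linear differential equation over $K(\zeta)$ in each of $r$ independent transversal directions. Together with $\cL F=0$, this gives (2).
\end{proof}

\section{Decomposition according to the index}

The series $F$ is usually not tame, because a Jacobi form of index $Q$ has exponents with quadratic part $Q$. In this section we split $F$ into pieces that have a single quadratic part.

\begin{proposition}\label{split}
We have $F=\sum_QF_Q$, where $Q$ runs through finitely many rational quadratic forms, and the following hold.
\begin{enumerate}
\item We have $\cL F_Q=0$ and $aF_Q=\sum_{j<\nu}a_jD^jF$. Here $a\ne0$ and the $a_j$ are polynomials over $\Q$ in the generators of $R$.
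\item Every exponent in the cusp expansion of $(aF_Q)(\alpha,-\frac1\tau)$ is $Q(\alpha)$ plus an affine function with rational coefficients.
\end{enumerate}
\end{proposition}

\subsection{The index as a curvature}
For $x=(y,y')\in\fa:=\C^r\oplus\C^r$, put $\delta_x:=\frac1{2\pi i}y\cdot\nabla_\alpha+y'\cdot\nabla_\beta$. These derivations commute with $D$ and preserve $K'$. Indeed, $\nabla_\alpha$ acts as $\nabla_z$, while $\nabla_\beta-\tau\nabla_\alpha$ sends $A(\lambda\cdot z)$ to $\lambda$ and kills the other generators. As a representation of $\SL_2(\Z)$, the space $\fa$ is a sum of $r$ copies of the standard one. Let $\fa_0:=\C^r\oplus0$.

A \emph{$\delta_x$-structure} on a differential module over $K'$ is an additive operator that commutes with $D$ and satisfies the Leibniz rule for $\delta_x$. We denote it by $\delta_x$ as well. It is the same as a splitting of the prolongation sequence
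\[
0\to\cM\to P_x\cM\to\cM\to0 .
\]
Here $P_x\cM:=\cM\oplus(\delta_x\otimes\cM)$, with $f(\delta_x\otimes m):=\delta_x\otimes fm-\delta_x(f)m$. The functor $P_x$ is exact. On a simple module, a $\delta_x$-structure is unique up to an additive constant.

Let $\cN:=K'[D]/K'[D]\cL$. By \eqref{cov}, $\cN$ is isomorphic to each of its twists by $\SL_2(\Z)$. So a subgroup $\Gamma$ of finite index fixes the isomorphism classes of its simple constituents. The module $\cM_0:=K'[D]F$ is a quotient of $\cN$.

Let $\cM_k$ be the differential module generated by the $z$-derivatives of $F$ of order at most $k$. It is finite-dimensional over $K'$, as one sees by differentiating $\cL F=0$. By Proposition \ref{holo}, for large $k$ the quotient $\C(\zeta)\cM_{k+1}/\C(\zeta)\cM_k$ is a finitely generated torsion module over $K'\otimes\C(\zeta)$. Its annihilator is a nonzero differential ideal, so the quotient vanishes. Hence $\cM_{k+1}$ belongs to $\mathcal C:=\langle\cM_k\rangle$. For $x\in\fa_0$, the module $P_x\cM_k$ embeds into $\cM_{k+1}\oplus\cM_k$. We conclude that
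\begin{equation}\label{stable}
\mathcal C\text{ is stable under }P_x\text{ for all }x\in\fa_0 .
\end{equation}

We also need the exponents of a module. Let $\widehat K$ be the field of formal series $\sum c_\rho(\beta)q^{\rho(\beta)}$. Here $\rho$ runs through integral affine functions with $\rho(\beta_0)\to\infty$, and the $c_\rho$ are meromorphic germs at $\beta_0$. The map $f\mapsto f^{0,\beta}$ embeds $K$ into $\widehat K$. The $\delta_x$ extend to $\widehat K(\tau)$ by
\[
\delta_{(y,0)}(cq^\rho)=(y\cdot\nabla\rho)cq^\rho,\qquad\delta_{(0,y)}(cq^\rho)=\left(y\cdot\nabla c+2\pi i\tau(y\cdot\nabla\rho)c\right)q^\rho .
\]
By Subsection \ref{sec:pv}, each simple constituent of $\cN$ has the form $S=K'\otimes_KS_0$. By Subsection \ref{sec:cusp}, $\widehat K\otimes S_0$ has a basis of generalized eigenvectors of $D$. We call their eigenvalues $\Delta(\beta)$, modulo integral affine functions, the \emph{exponents} of $S$.

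\begin{lemma}\label{curv}
Let $S$ be a simple constituent of $\cM_0$. Then $S$ has $\delta_x$-structures for all $x\in\fa$, and $B_S(y,y'):=[\delta_{(0,y)},\delta_{(y',0)}]$ is a symmetric bilinear form with values in $\C$. Every exponent of $S$, or of a twist of $S$ by $\SL_2(\Z)$, is a quadratic polynomial with Hessian $B_S$.
\end{lemma}

\begin{proof}
Let $x\in\fa_0$, and let $I$ be an injective cogenerator of $\mathcal C$. By \eqref{stable}, its prolongation sequence splits, so $I$ has a $\delta_x$-structure. This induces a derivation of the finite-dimensional algebra $\operatorname{End}(I)$, and derivations preserve the radical. Hence $\delta_x$ preserves the common kernel of the radical, which is the socle of $I$. Projecting onto the direct summand $S$ of the socle gives a $\delta_x$-structure on $S$.

Since $\Gamma$ fixes $S$ and $\Gamma\fa_0$ spans $\fa$, we obtain $\delta_x$-structures for all $x$, which we choose linearly in $x$. Their commutators are endomorphisms of $S$, hence constants, and do not depend on the choices. They define an alternating form on $\fa$ that is invariant under $\Gamma$, and so under $\SL_2(\C)$. Thus $B_S$ is symmetric, and all twists of $S$ have the same form. The following computation applies equally to these twists.

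Let $X:=\frac1{2\pi i}\frac{d}{d\tau}$ act on $S=K(\tau)\otimes_KS_0$ through the first factor, treating $K$ as constant. It commutes with $D$, and $[X,\delta_{(0,y)}]$ is a $\delta_{(y,0)}$-structure. So we may take $\delta_{(y,0)}=[X,\delta_{(0,y)}]$.

Let $\Delta$ be an exponent. If $(D-\Delta)^jb=0$, then $(D-\Delta)^{j+1}\delta_xb=0$. Hence the summand of $\widehat K(\tau)\otimes S_0$ that belongs to $\Delta$ is stable under $X$ and all $\delta_x$. Let $m$ be its rank. Its determinant has a generator $b$ with $Xb=0$ and $Db=m\Delta b$. Since $\delta_{(0,y)}$ commutes with $D$, we have
\[
\delta_{(0,y)}b=\left(2\pi i\tau\,m\,y\cdot\nabla\Delta+c_y(\beta)\right)b,\qquad\text{and so}\qquad\delta_{(y,0)}b=m(y\cdot\nabla\Delta)b .
\]
Taking the commutator gives $mB_S(y,y')=m(y\cdot\nabla)(y'\cdot\nabla)\Delta$.
\end{proof}

\begin{lemma}\label{ext}
If $S_1$ and $S_2$ are simple and have a nonsplit extension in $\langle\cM_0\rangle$, then $B_{S_1}=B_{S_2}$.
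\end{lemma}

\begin{proof}
The space $\mathcal V:=\operatorname{Ext}^1(S_1,S_2)$ is the cokernel of $D$ on $\operatorname{Hom}_{K'}(S_1,S_2)$. The $\delta_x$ act on it, and their commutators are the constants given by $B_{S_2}-B_{S_1}$. The group $\Gamma$ acts projectively on $\mathcal V$, and it transforms $\delta_x$ into $\delta_{\gamma x}$ up to a constant.

Let $0\ne\epsilon\in\mathcal V$ be the given class. The classes of extensions lying in $\langle\cN\rangle$ form a finite-dimensional $\Gamma$-stable space. So $\mathcal V_0:=\operatorname{span}(\Gamma\epsilon)$ is finite-dimensional. The classes lying in $\mathcal C$ also form a finite-dimensional space. By \eqref{stable}, it is stable under $\delta_x$ for $x\in\fa_0$, because applying $\delta_x$ to an extension gives a subquotient of its prolongation. Thus for $x\in\fa_0$ a nonzero polynomial in $\delta_x$ kills $\epsilon$.

Let $\mathcal W$ be the space generated from $\mathcal V_0$ by all the $\delta_x$, filtered by the number of operators applied. Then $\operatorname{gr}\mathcal W$ is a finitely generated module over $\operatorname{Sym}(\fa)$, and $\Gamma$ permutes its finitely many associated primes. The image $\bar\epsilon$ of $\epsilon$ is killed by a power of $\fa_0$. So every associated prime of the submodule generated by $\bar\epsilon$ contains $\fa_0$. Such a prime is fixed by a subgroup of finite index in $\Gamma$, and therefore contains $\fa$.

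It follows that a power of $\fa$ kills $\bar\epsilon$, and hence all its translates by $\Gamma$. Thus $\mathcal W$ is finite-dimensional. Commutators have trace zero on $\mathcal W\ne0$, and so $B_{S_1}=B_{S_2}$.
\end{proof}

\subsection{Proof of Proposition \ref{split}}
By Lemma \ref{ext}, we have a canonical decomposition $\cM_0=\bigoplus_B\cM^B$, where all constituents $S$ of $\cM^B$ have $B_S=B$. Since $\tau$ is transcendental over the $q$-series, $\cM_0=K'\otimes_KK[D]F$. The automorphisms $\tau\mapsto\tau+c$ of $K'/K$ preserve the summands, so the decomposition descends to $K[D]F$.

Let $F_Q$ be the component of $F$ in $\cM^B\ne0$, where $Q(y):=\frac12B(y,y)$. Then $F_Q\ne0$, $\cL F_Q=0$, and $aF_Q=\sum_{j<\nu}a_jD^jF$ for some $a\ne0$ and $a_j$ in $R$. Expanding $f(\alpha,-\frac1\tau)$ for $f\in\cM^B$ defines a solution of a twist of $\cM^B$. By Lemma \ref{curv}, the exponents of $(aF_Q)(\alpha,-\frac1\tau)$ are therefore quadratic polynomials with quadratic part $Q$. Modulo integral affine functions, they are exponents of $F(\alpha,-\frac1\tau)$.

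We claim that every exponent $\Delta$ of $F(\alpha,-\frac1\tau)$ has rational coefficients. For $\alpha$ near $\beta_0$ and outside a proper analytic subset, the corresponding term is nonzero, and $\Delta(\alpha)$ differs from the values of all other exponents. Take such an $\alpha\in\Q^r$. Let $t$ be the reciprocal of the $j$-invariant, so that $q\in t+t^2\Z[[t]]$. Then $t^{-h}F(\alpha,\tau)$ is a power series in $t$ whose coefficients are cyclotomic integers. It is holonomic, since the $g_j(\alpha,\tau)$ are modular forms. Its conjugates arise from multiples of $\alpha$, so they converge. It is thus a $G$-function. The function $F(\alpha,-\frac1\tau)$ is another branch of $F(\alpha,\tau)$ at $t=0$. So $\Delta(\alpha)\in\Q$ by the theorem of Chudnovsky and Katz. These $\alpha$ are Zariski dense, which proves the claim and (2).

Finally, $\operatorname{Aut}(\C)$ acts on $K[D]F$ through the coefficients of $q$-expansions. The exponents of a module are determined by formal series over $\overline{\C(\beta)}$, so $\operatorname{Aut}(\C)$ acts on them through their coefficients. As $B$ is rational, $F_Q$ is fixed. Hence $a$ and the $a_j$ can be chosen over $\Q$. \qed

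\section{Algebraic solutions and proof of Theorem \ref{main}}

\subsection{Algebraic solutions}
Let $\mathcal Y$ be the variety of tuples $(G_4,G_6,P_1,\dots,P_r)$, where $(G_4,G_6)$ defines an elliptic curve $\mathcal E$, the $P_j$ are points of $\mathcal E$, and $\sum_j\lambda_jP_j\ne0$ for all $\lambda\in\Lambda$. Then $\mathcal X:=\operatorname{Spec}R[\eta^{-24}]$ is $\mathcal Y\times\mathbb A^{r+1}$, the additional coordinates being $G_2$ and the $A(z_j)$. We regard $D$ as a vector field on $\mathcal X$. Let $\mathcal U\subset\mathcal E^r$ be a fibre of $\mathcal Y$ over the $(G_4,G_6)$-plane, and let $\Pi$ be the kernel of $\pi_1(\mathcal U)\to\pi_1(\mathcal E^r)$.

\begin{lemma}\label{alg}
Let $\phi$ be algebraic over $K$ and satisfy a monic modular differential equation. Then $\phi$ is a regular function on a finite \'etale cover of $\mathcal X$. If $\phi$ is fixed by $\Pi$, then it is a quasi-Jacobi form of index $0$.
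\end{lemma}

\begin{proof}
We first show that no prime divisor of $\mathcal X$ is tangent to $D$. For $\gamma\in\SL_2(\C)$, the functions $(\gamma f)^{\alpha,\beta}(\tau)$, $f\in R$, parametrize an integral curve of $D$. These curves cover $\mathcal X$. Suppose that a component of $\{f=0\}$ is tangent to $D$, where $f\ne0$. Then $(\gamma f)^{\alpha,\beta}\equiv0$ for $(\gamma,\alpha,\beta)$ in a hypersurface. But by Lemma \ref{dense}, this confines $(\alpha,\beta)$ to countably many affine subspaces of codimension two, which is impossible.

So $D$ is transversal to every divisor at a general point, and the monic equation continues each branch of $\phi$ holomorphically across it. Purity of the branch locus gives the first claim.

We may take the cover to be Galois. It has the form $\widetilde{\mathcal Y}\times\mathbb A^{r+1}$. The action of $\C^\times$ given by the weight lifts to an action of a finite cover of $\C^\times$. This action commutes with deck transformations and preserves the solutions of the equation. So we may assume that $\phi\ne0$ is homogeneous of weight $k\in\Q$. It is a polynomial in $G_2$ and the $A(z_j)$, whose coefficients are homogeneous functions on $\widetilde{\mathcal Y}$ fixed by $\Pi$. These are meromorphic Jacobi forms of index $0$ for a subgroup of finite index, with weights in $k+\Z$ and a multiplier of finite order.

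It remains to see that $k\in\Z$. At a suitable torsion point, $\phi$ restricts to a quasimodular form $f\ne0$ of weight $k$. For $\gamma$ in a subgroup of finite index, all $f(\gamma\tau)$ solve one linear differential equation. So the $(c\tau+d)^k$ span a finite-dimensional space over the field generated by $\tau$ and the periodic functions. This forces $k\in\Z$.
\end{proof}

\subsection{Continuation in $z$}
Integrality now enters again, to exclude branch points.

\begin{lemma}\label{single}
Let $z_0\in\Q^r$, and let $\xi$ be transversal. For a suitable $N$, the function $F(z_0+s\xi,\tau)$ continues to a single-valued holomorphic function on $\{(s,\tau)\in\C\times\HH:Ns\notin\Z+\Z\tau\}$.
\end{lemma}

\begin{proof}
Put $x:=e(s)$. The Galois conjugates of $q^{-h}F(z_0+s\xi,\tau)$ arise by replacing $z_0$ by its multiples. Their span has a basis in $\Z[x^{\pm1}][[q]]$, and it suffices to treat an element $f$ of this basis. Choose $N$ such that all the corresponding equations are regular for $Ns\notin\Z+\Z\tau$. For fixed $s$, they continue $f$ along every path in $\tau$ that avoids these points.

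For $b\in\frac1N\Z$, let $\mathcal D_b$ be the domain $|q|^b<|x|<|q|^{b-1/N}$. The series $f$ is holomorphic for $|q|^{1/N}<|x|<|q|^{-1/N}$. Suppose, for some $b>0$, that $f$ is single-valued up to $\mathcal D_b$ and that its Laurent series on $\mathcal D_b$ has integer coefficients. Substitute $q=t^N$ and $x=yq^b$, and write
\[
f=\sum_{n\in\Z}f_n(y)t^n .
\]
Each $f_n$ has integer coefficients and converges for $|y|>1$, so it lies in $\Z((y^{-1}))$.

A path in $y$ can be realized by varying $t$ with $x$ fixed. Hence $f$ continues to the product of a small punctured $t$-disc with the universal cover of $\{\frac12<|y|<2,\ y^N\ne1\}$. In particular, each $f_n$ continues across the unit circle. By the P\'olya--Carlson theorem it is a rational function, and its expansion at $y=0$ has integer coefficients. Therefore $f$ is single-valued across $|x|=|q|^b$, and its Laurent series on $\mathcal D_{b+1/N}$ is integral. The lemma follows by induction, and by the same argument with $x^{-1}$ in place of $x$.
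\end{proof}

\subsection{Proof of Theorem \ref{main}}
After replacing $z$ by a multiple and enlarging $\Lambda$, we may write each $Q$ of Proposition \ref{split} as $\frac12\sum_{\lambda\in\Lambda}m_\lambda(\lambda\cdot z)^2$ with $m_\lambda\in\Z$. Fix $Q$, and put
\[
G:=F_Q\prod_\lambda\Theta(\lambda\cdot z)^{-m_\lambda}.
\]
Since the logarithmic derivative of $\Theta(\lambda\cdot z)$ lies in $R_0$ and has weight $2$, the series $G$ satisfies a monic modular differential equation $\cL_1G=0$.

\emph{Step 1: separation of variables.} Lemma \ref{growth} applies to $\Theta(\lambda\cdot z)^{\pm1}$. By the transformation law of $\vartheta$, the exponents of these series are $\pm\frac12(\lambda\cdot\alpha)^2$ plus rational affine functions. By Proposition \ref{split}, $aG$ therefore becomes tame after multiplication by a Laurent polynomial in $\zeta$. So $G$ is algebraic over $K(\zeta)$, by Proposition \ref{holo}.

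Let $\Phi$ be the $\C$-vector space of those solutions of $\cL_1$ that are algebraic over $K$. The algebraic solutions are the ones fixed by the identity component of the Galois group, and this group commutes with extension of the constants to $\overline{\C(\zeta)}$. Hence
\begin{equation}\label{sep}
G=\sum_jb_j(z)\phi_j(z,\tau),\qquad b_j\in\overline{\C(\zeta)},\quad\phi_j\in\Phi .
\end{equation}
We choose both families linearly independent over $\C$. We regard \eqref{sep} as an identity of holomorphic functions on a small ball around a general point $(z_1,\tau_1)$ with $z_1$ real. We may assume that $a$, and the Wronskian in $\tau$ of a basis of $\Phi$, do not vanish on this ball.

\emph{Step 2: the $\phi_j$ are fixed by $\Pi$.} We may assume that $r\ge1$. Let $\xi$ be primitive and transversal, and let $z_0\in\Q^r$ be close to $z_1$. For $\tau=\tau_1$, remove from the line $z_0+\C\xi$ the points with $\lambda\cdot z\in\Z+\Z\tau$ for some $\lambda\in\Lambda$.

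Consider a loop that runs to a puncture with $\im s\ne0$, encircles it, and returns along the same path. The branch points of the $b_j$ do not depend on $\tau$, so for general $\tau_1$ this loop fixes each $b_j$. By Lemma \ref{single} and Proposition \ref{split}, it fixes $G$. Since the Wronskian does not vanish, it fixes the element $\phi:=\sum_jb_j(z_0)\phi_j$ of $\Phi$.

The monodromy group of $\Phi$ is finite, so the translation by some nonzero multiple of $\tau\xi$ acts trivially. Conjugating by it moves real punctures to non-real ones. Thus $\phi$ is fixed by all loops in the punctured line.

Let $\mathcal E_\xi\subset\mathcal E^r$ be the image of $\C\xi$. If $z_0$ avoids a proper closed subset of $\mathcal E^r$, the sequence
\[
\pi_1\left(\mathcal U\cap(z_0+\mathcal E_\xi)\right)\to\pi_1(\mathcal U)\to\pi_1\left(\mathcal E^r/\mathcal E_\xi\right)
\]
is exact \cite[Lemma 1.5]{No}. Every element of $\Pi$ is then represented by a loop in the punctured line, so $\Pi$ fixes $\phi$. As $z_0$ varies, these elements $\phi$ span the same space as the $\phi_j$. By Lemma \ref{alg}, the $\phi_j$ are quasi-Jacobi forms of index $0$, for a group $\Gamma'\ltimes(N\Z^r)^2$. We may assume that $N\ge3$ and that $\Gamma'$ is normal in $\Gamma(N)$.

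\emph{Step 3: the level.} Let $K_N\supset K$ be the field generated by $G_2$, the modular forms on $\Gamma(N)$, and the values of $A,\wp,\wp'$ at the $z_j/N$. Let $\mathcal F(\Gamma')$ be the field of modular functions on $\Gamma'$. Then $\phi_j\in K_N\mathcal F(\Gamma')$, so its $q$-coefficients lie in $\C(\zeta^{1/N})$. By Cramer's rule, $b_j\in\C(\zeta^{1/N})$. By Galois theory,
\[
K_N\bigl(\zeta^{1/N},G\bigr)=K_N\bigl(\zeta^{1/N}\bigr)\mathcal F(\Gamma'')
\]
for some group $\Gamma''$ between $\Gamma'$ and $\Gamma(N)$.

For a suitable $M$, every element of the left-hand side is a quotient of elements of the ring $\C\otimes\Z[\zeta^{\pm1/N}]((q^{1/M}))$. Let $f\in\mathcal F(\Gamma'')$ be holomorphic on $\HH$. Comparing the coefficients of a monomial in $\zeta$ shows that $f$ lies in the fraction field of $\C\otimes\Z((q^{1/M}))$. This ring is integrally closed, because $\Z((t))$ is a unique factorization domain and normality is preserved by field extensions in characteristic zero. It contains the $j$-invariant, over whose polynomial ring $f$ is integral. So it contains $f$.

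Write $f=\sum c_if_i$ with $f_i\in\Z((q^{1/M}))$ and $c_i$ linearly independent over $\Q$. Each $f_i$ is a linear combination of conjugates of $f$ under $\operatorname{Aut}(\C)$, and these are weakly holomorphic modular functions on subgroups of finite index. By \cite{CDT}, the $f_i$, and hence $f$, are modular on a congruence subgroup. Such $f$ generate $\mathcal F(\Gamma'')$. After enlarging $N$, we therefore have $G\in K_N(\zeta^{1/N})$. Linear disjointness and \eqref{sep} then give $\phi_j\in K_N$. So the $\phi_j$ have congruence level.

\emph{Step 4: the denominator.} We now multiply back by the $\Theta(\lambda\cdot z)^{m_\lambda}$, use \eqref{Theta} to replace $\Theta$ by $\vartheta$, and sum over $Q$. After a change of notation, this gives $F=\sum_jb_j\phi_j$, where $b_j\in\C(\zeta^{1/N})$ and the $\phi_j$ are quasi-Jacobi forms of congruence level. Omitting redundant terms, we may assume that the $\phi_j$ are linearly independent over $\C(\zeta^{1/N})$. Their Wronskian in $\tau$ is then a product of powers of the $\vartheta(\lambda\cdot z)$ and a nonzero element $W$ of $K_N$.

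The element $W$ satisfies a polynomial equation over $R$ with nonzero constant term. By Lemma \ref{dense}, $W(z,\cdot)\not\equiv0$ for every irrational $z$. By Lemma \ref{conv} and Cramer's rule, the $b_j$ are holomorphic at all such $z$. Each polar divisor of $b_j$ thus lies in the countable union of the hypersurfaces $\zeta^\lambda=1$, $\lambda\in\Z^r\setminus\{0\}$, and hence in one of them. So a product $\prod_i(1-\zeta^{\lambda_i})$ turns all the $b_j$ into Laurent polynomials in $\zeta^{1/N}$. This is \eqref{weyl}, and its form is unchanged when we undo the rescaling of $z$. \qed

\section{Characters of vertex algebras}

\subsection{Proof of Theorem \ref{voa}}
The character has integer Laurent polynomials as coefficients. So it suffices to find a monic modular differential equation. We adapt the argument of \cite{AK}; see \cite{AEL,Li} for closely related versions.

Let $T:=(\C^\times)^r$, and let $V=\bigoplus_\lambda V^\lambda$ be the weight decomposition. We use Zhu's vertex operators $Y[a,t]=\sum a[n]t^{-n-1}$ and the corresponding grading. These define a vertex operator algebra that is $T$-equivariantly isomorphic to $V$. For $b\in V^0$, put $Z(b):=\operatorname{tr}_Mo(b)\,\zeta\,q^{L(0)-c/24}$, where $o(b)$ is the zero mode. For homogeneous $a\in V^\lambda$ and $b\in V^{-\lambda}$, Zhu's recursion \cite{Zhu} and its twisted form \cite{MTZ} give the following identities of formal series:
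\begin{align*}
Z(a[-1]b)&=\sum_{k\ge1}e_k(\lambda\cdot z)Z(a[k-1]b)&&(\lambda\ne0),\\
Z(a[0]b)=0,\qquad Z(a[-2]b)&=\sum_{k\ge2}c_kG_{2k}Z(a[2k-2]b)&&(\lambda=0),\\
\fd Z(b)&=Z(L[-2]b)+\sum_{k\ge2}c_k'G_{2k}Z(L[2k-2]b)&&(\lambda=0).
\end{align*}
Here $c_k$ and $c'_k$ are constants. The twisted Eisenstein series $e_k$ are polynomials of weight $k$ in $A,\wp,\wp',G_4,G_6$.

Let $X:=\operatorname{Spec}V/C_2(V)$, and let $\mathcal O$ be the coordinate ring of the fixed scheme $X^T$. The quotient of $V^0$ by the vectors on the left-hand sides of the first two lines is $\mathcal O/\{\mathcal O,\mathcal O\}$. Since $T$ is connected, it preserves each of the finitely many symplectic leaves of $X$. Its fixed locus in a leaf is smooth and symplectic, and the Hamiltonian vector fields of invariant functions span the tangent spaces of this locus. So $X^T$ has finitely many symplectic leaves. By Etingof and Schedler \cite{ES}, this implies that $\mathcal O/\{\mathcal O,\mathcal O\}$ is finite-dimensional.

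Choose finitely many homogeneous vectors $b_1=\mathbf 1,b_2,\dots,b_m$ that span this quotient. By induction on the weight, the identities above give $\fd Z(b_i)=\sum_jf_{ij}Z(b_j)$. Here, for a sufficiently large $\Lambda$, the $f_{ij}$ are homogeneous elements of $R_0$ of the appropriate weights. Iterating, we express each $\fd^nZ(\mathbf 1)$ by a homogeneous vector in $R_0^m$. As $R_0$ is Noetherian, one of these vectors is a homogeneous $R_0$-linear combination of the earlier ones. This is the required equation. \qed

\subsection{Proof of Corollary \ref{orb}}
Let $F$ be the character of $M$, refined by a maximal torus of $G$. By Weyl's integration formula, the character of $\operatorname{Hom}_G(W,M)$ is a finite linear combination of Fourier coefficients of $F$ in $z$. We compute these from \eqref{weyl}, taking $\im z$ small and generic.

A product of functions $\vartheta(\lambda\cdot z)$ clears the poles of each Jacobi form occurring in the $\phi_j$. The resulting numerator has a theta decomposition, whose coefficients are weakly holomorphic congruence forms of weight in $\frac12\Z$. Moreover, $A=\vartheta'/\vartheta$, and $\eta\vartheta'$ is a theta series with linear coefficients. It remains to expand the denominators. After changing the signs of some of the $\lambda$, we may use the geometric series and the classical identity
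\[
\frac1{\vartheta(z)}=-\frac1{\eta^2}\Bigl(\sum_{m,n\ge0}-\sum_{m,n<0}\Bigr)(-1)^nq^{\frac{n(n+1)}2+mn}\zeta^{m+\frac12}\qquad(|q|<|\zeta|<1).
\]
Thus $F$ is a finite sum of quasimodular forms times absolutely convergent series
\[
\sum_n\chi(n)P(n)q^{\mathcal Q(n)}\zeta^{\mu(n)}
\]
over the lattice points of rational polyhedra, with $\mu$ rational and affine. Taking a Fourier coefficient imposes a linear condition on $n$, and so gives a polyhedral theta series. It converges on all of $\HH$, since $\im z$ can be taken arbitrarily small. \qed

\begin{remark}
If the $\phi_j$ are Jacobi forms without poles, then only $\prod_i(1-\zeta^{\lambda_i})^{-1}$ has to be expanded. Its coefficients form a vector partition function, which is piecewise quasi-polynomial. The series above are then false theta functions on positive definite lattices of rank at most $r$. These are the functions studied in \cite{BKM,BKMN,Mu}.
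\end{remark}

\section{Conclusion and further questions}

We end with three problems that our results leave open.

\begin{itemize}
\item[(1)] We have not studied the modular transformations of the indefinite series in Corollary \ref{orb}. Are these characters always holomorphic quantum modular forms, with depth bounded in terms of the rank of $G$?

\item[(2)] Theorem \ref{main} allows several indices, as it must, since a sum of solutions is again a solution of a monic equation. Does a simple quasi-lisse algebra have only one? This would attach a level to every continuous symmetry, whether or not it is generated by currents.

\item[(3)] Our proof does not bound the denominator in \eqref{weyl}. In \eqref{triplet} and in \cite{BKM} it is a Weyl denominator. It would be useful to determine it from the action of the torus on $V/C_2(V)$, since it controls the depth of the false theta functions.
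\end{itemize}

\begin{thebibliography}{99}

\bibitem{AdM} D. Adamovi\'c and A. Milas, \emph{On the triplet vertex algebra $W(p)$}, Adv. Math. \textbf{217} (2008).

\bibitem{AM} G. Anderson and G. Moore, \emph{Rationality in conformal field theory}, Comm. Math. Phys. \textbf{117} (1988).

\bibitem{An} Y. Andr\'e, \emph{S\'eries Gevrey de type arithm\'etique, I}, Ann. of Math. \textbf{151} (2000).

\bibitem{AEL} T. Arakawa, J. van Ekeren, and H. Li, \emph{Modular invariance of characters of quasi-lisse vertex algebras}, arXiv:2605.29921.

\bibitem{AK} T. Arakawa and K. Kawasetsu, \emph{Quasi-lisse vertex algebras and modular linear differential equations}, in: Lie groups, geometry, and representation theory, Progr. Math. \textbf{326} (2018).

\bibitem{Bo} J.-B. Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES \textbf{93} (2001).

\bibitem{BKM} K. Bringmann, J. Kaszian, and A. Milas, \emph{Higher depth quantum modular forms, multiple Eichler integrals, and $\mathfrak{sl}_3$ false theta functions}, Res. Math. Sci. \textbf{6} (2019); arXiv:1704.06891.

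\bibitem{BKMN} K. Bringmann, J. Kaszian, A. Milas, and C. Nazaroglu, \emph{Higher depth false modular forms}, arXiv:2109.00394.

\bibitem{BM} K. Bringmann and A. Milas, \emph{$W$-algebras, higher rank false theta functions, and quantum dimensions}, Selecta Math. \textbf{23} (2017).

\bibitem{CDT} F. Calegari, V. Dimitrov, and Y. Tang, \emph{The unbounded denominators conjecture}, J. Amer. Math. Soc. \textbf{38} (2025).

\bibitem{Ca} F. Carlson, \emph{\"Uber Potenzreihen mit ganzzahligen Koeffizienten}, Math. Z. \textbf{9} (1921).

\bibitem{ES} P. Etingof and T. Schedler, \emph{Poisson traces and $D$-modules on Poisson varieties}, Geom. Funct. Anal. \textbf{20} (2010).

\bibitem{FT} B. Feigin and I. Tipunin, \emph{Logarithmic CFTs connected with simple Lie algebras}, arXiv:1002.5047.

\bibitem{KM} M. Krauel and G. Mason, \emph{Vertex operator algebras and weak Jacobi forms}, Internat. J. Math. \textbf{23} (2012).

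\bibitem{Li} H. Li, \emph{Quasi-lisse vertex (super)algebras}, arXiv:2308.04993.

\bibitem{Lib} A. Libgober, \emph{Elliptic genera, real algebraic varieties and quasi-Jacobi forms}, in: Topology of stratified spaces, MSRI Publ. \textbf{58} (2011).

\bibitem{MTZ} G. Mason, M. Tuite, and A. Zuevsky, \emph{Torus $n$-point functions for $\R$-graded vertex operator superalgebras and continuous fermion orbifolds}, Comm. Math. Phys. \textbf{283} (2008).

\bibitem{Mi} M. Miyamoto, \emph{Modular invariance of vertex operator algebras satisfying $C_2$-cofiniteness}, Duke Math. J. \textbf{122} (2004).

\bibitem{Mo} A. Moriwaki, \emph{Arithmetic height functions over finitely generated fields}, Invent. Math. \textbf{140} (2000).

\bibitem{Mu} Y. Murakami, \emph{A framework for proving quantum modularity: Application to Witten's asymptotic expansion conjecture}, arXiv:2508.21710.

\bibitem{Na} F. Nazarov, \emph{Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type}, St. Petersburg Math. J. \textbf{5} (1994).

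\bibitem{No} M. Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. \textbf{16} (1983).

\bibitem{PS} M. van der Put and M. Singer, \emph{Galois theory of linear differential equations}, Springer, 2003.

\bibitem{Su} S. Sugimoto, \emph{On the Feigin--Tipunin conjecture}, Selecta Math. \textbf{27} (2021).

\bibitem{Zhu} Y. Zhu, \emph{Modular invariance of characters of vertex operator algebras}, J. Amer. Math. Soc. \textbf{9} (1996).

\end{thebibliography}

\end{document}
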